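\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sol}{Sol}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cA}{\mathcal{A}}
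\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\hD}{\widehat{D}}
\newcommand{\hY}{\widehat{Y}}
\newcommand{\affY}{Y(\hat{\g})}

\begin{document}
\allowdisplaybreaks

\title{Monodromy of the Elliptic Casimir Connection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Toledano Laredo and Yang that the monodromy of the elliptic Casimir connection is given by the quantum Weyl group operators of the quantum toroidal algebra. For every simple Lie algebra of rank at least two, we construct an isomorphism between completions of the quantum toroidal algebra and the deformed double current algebra which matches the two braid group actions. We also prove the PBW theorem for the deformed double current algebra, by comparing it with the affine Yangian.
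\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to compute the monodromy of the elliptic Casimir connection. On the way we determine the structure of the algebra in which the connection takes its values.

Kodera~\cite{Ko} studied the braid group action on Yangians defined by triple exponentials. He pointed out that it is smaller than Lusztig's action on quantum loop algebras, since a lattice of symmetries is lost in the degeneration. Starting from the quantum toroidal algebra one can degenerate twice, first to the affine Yangian and then to the deformed double current algebra $D$ of Guay~\cite{G07} and Guay--Yang~\cite{GY}. Both lattices are then lost. The missing symmetries are expected to come back as the monodromy of Casimir connections.

The monodromy of the rational Casimir connection was identified with Lusztig's operators by Toledano Laredo~\cite{TL08,TL16}, and for Kac--Moody Lie algebras by Appel--Toledano Laredo~\cite{ATL}. The trigonometric connection~\cite{TL11} takes values in the Yangian. Its monodromy was computed for tensor products of evaluation modules of $Y(\fsl_2)$ by Gautam--Toledano Laredo~\cite{GTLsl2}. More general results have been announced by the same authors (see~\cite{EV,TLY}), and by Bezrukavnikov--Okounkov for quiver varieties (see~\cite{Ok}). Toledano Laredo--Yang~\cite{TLY} constructed the elliptic connection, with values in a completion $\hD$ of $D$. They conjectured that its monodromy is described by the quantum Weyl group operators of the quantum toroidal algebra $U$. As far as we know, this has been open in every type.

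To make the conjecture precise one needs a map from $U$ to $\hD$. One should also know that $D$ has the expected size, and we are aware of a proof of this only in type A~\cite{G07}. We prove the following for every simple Lie algebra $\g$ of rank at least two.
\begin{enumerate}
\item The algebra $D$ is a flat deformation of the enveloping algebra of the universal central extension of $\g[u,v]$ (Theorem~\ref{thm:PBW}).
\item Each modular parameter $\tau$ gives an embedding of $U$, with trivial central charges, into $\hD$. It becomes an isomorphism after completion (Theorem~\ref{thm:main}(ii)).
\item Under this embedding the monodromy is given by the quantum Weyl group operators, up to an explicit central factor (Theorem~\ref{thm:main}(i)).
\end{enumerate}
Here the parameter $\hbar$ is formal. Corollary~\ref{cor:numerical} treats finite-dimensional modules with $\hbar\in\C\setminus\mathbb{Q}$.

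Let us explain the method. Each polar hyperplane of the connection determines a copy of $\fsl_2$ in the algebra of flat sections. We obtain the Drinfeld generators of $U$ from these copies by one universal formula. The relations among the copies attached to two nodes turn out to follow from local ones. Hence they can be checked on any connection with the same local structure. We check them on the trigonometric connection in rank two, where we identify our generators with the contour integrals of Gautam--Toledano Laredo~\cite{GTL2}.

Several ingredients have earlier origins. Gluing local solutions is in the spirit of \cite{DCP,TL08}. Reduction to rank one at infinity goes back to Cherednik~\cite{Ch}, and a reduction of the trigonometric conjecture to $\fsl_2$ is credited to Gautam--Toledano Laredo in~\cite{TLY}. The Gamma factors in our formula are of the kind found by Xu~\cite{Xu} in Stokes matrices. The use of the coproduct in the proof of the PBW theorem follows Guay--Regelskis--Wendlandt~\cite{GRW}.

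The paper is organized in the following way. Section~\ref{sec:alg} introduces the algebras. In Section~\ref{sec:conn} we define the connection and state the main theorem. The PBW theorem is proved in Section~\ref{sec:PBW}. In Section~\ref{sec:wall} we study the copies of $\fsl_2$ attached to hyperplanes, and in Section~\ref{sec:proof} we prove the main theorem. Appendix~\ref{app} contains the analysis in rank one.

\section{Algebras}\label{sec:alg}

\subsection{Notation}

Fix a complex simple Lie algebra $\g$ of rank at least two. Let $\h$ be a Cartan subalgebra, $R$ the set of roots, $\alpha_i$ $(i\in I)$ the simple roots, $\theta$ the highest root, $Q^\vee$ the coroot lattice and $W$ the Weyl group. Normalize the invariant form so that $d_\alpha=(\alpha,\alpha)/2$ is $1$ for short roots. Choose root vectors with $(x_\alpha,x_{-\alpha})=1$ such that the $d_\alpha^{-1/2}x_\alpha$ belong to a Chevalley basis. Put
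\[
\{a,b\}=ab+ba,\qquad h_\alpha=[x_\alpha,x_{-\alpha}],\qquad \kappa_\alpha=\{x_\alpha,x_{-\alpha}\}.
\]
We identify $\fsl_2$ with the subalgebra $\fsl_2^\alpha$ by $e=d_\alpha^{-1/2}x_\alpha$, $f=d_\alpha^{-1/2}x_{-\alpha}$. When a formula for $\fsl_2$ is applied to $\fsl_2^\alpha$, the parameter $\hbar$ is replaced by $d_\alpha\hbar$. Put $\hat I=I\sqcup\{0\}$, $\alpha_0=-\theta$, $d_i=d_{\alpha_i}$ and $a_{ij}=(\alpha_i,\alpha_j)/d_i$. Any two nodes of $\hat I$ span a diagram of finite type.

For a commutative algebra $S$, the universal central extension of $\g\otimes S$ is $\mathfrak{L}(S)=\g\otimes S\oplus\Omega^1_S/dS$ by~\cite{Kas}. Its bracket is $[Xa,X'a']=[X,X']aa'+(X,X')\,a'da$. It is perfect, so a homomorphism from it is determined by its values modulo the center of the target. Put $L=\mathfrak{L}(\C[u,v])$, graded by $\deg u=\deg v=1$, and let $\hat L$ be its completion. The exterior derivative identifies the center of $L$ with $\C[u,v]\,du\wedge dv$.

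A function with values in a completed graded algebra $\cA=\prod_{n\ge0}\cA_n$ is called holomorphic if each component is a holomorphic function with values in a finite-dimensional subspace. All our connection forms have positive degree, so their equations can be solved degree by degree.

\subsection{Affine Yangian}

The affine Yangian $\affY$ is the $\C[\hbar]$-algebra generated by $x^\pm_{i,r}$, $h_{i,r}$ $(i\in\hat I,\ r\ge0)$ with the relations
\begin{gather*}
[h_{i,r},h_{j,s}]=0,\qquad [x^+_{i,r},x^-_{j,s}]=\delta_{ij}h_{i,r+s},\qquad [h_{i,0},x^\pm_{j,s}]=\pm(\alpha_i,\alpha_j)x^\pm_{j,s},\\
[h_{i,r+1},x^\pm_{j,s}]-[h_{i,r},x^\pm_{j,s+1}]=\pm\tfrac\hbar2(\alpha_i,\alpha_j)\{h_{i,r},x^\pm_{j,s}\},\\
[x^\pm_{i,r+1},x^\pm_{j,s}]-[x^\pm_{i,r},x^\pm_{j,s+1}]=\pm\tfrac\hbar2(\alpha_i,\alpha_j)\{x^\pm_{i,r},x^\pm_{j,s}\},\\
\operatorname{Sym}_{r_1,\dots,r_m}[x^\pm_{i,r_1},\dots,[x^\pm_{i,r_m},x^\pm_{j,s}]\dots]=0\qquad(i\ne j,\ m=1-a_{ij}).
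\end{gather*}
It is graded by the second index, with $\deg\hbar=1$. For a proper subset of $\hat I$ the same relations define the Yangian $Y(\fl)$ of a semisimple Lie algebra $\fl$. Define a linear map $A$ on the span of the $h_{i,0}$ by $A(h_{i,0})=h_{i,1}-\frac\hbar2h_{i,0}^2$. Then
\begin{equation}\label{eq:shift}
[A(h),x^\pm_{j,r}]=\pm\alpha_j(h)x^\pm_{j,r+1}.
\end{equation}
The elements $c=h_{0,0}+h_\theta$ and $A(c)$ are central in $\affY$. We use the following known facts.
\begin{enumerate}
\item[(Y1)] $Y(\fl)$ is free over $\C[\hbar]$ and $Y(\fl)/\hbar=U(\fl[w])$~\cite{Lev}. A homogeneous element acting by zero on all finite-dimensional modules with $\hbar=1$ is zero~\cite[Appendix]{GTL1}.
\item[(Y2)] There is an $\fl$-equivariant linear map $J\colon\fl\to Y(\fl)$ of degree one with $J(h)=A(h)+\frac\hbar4\sum_{\alpha>0}\alpha(h)\kappa_\alpha$, the sum being over the positive roots of $\fl$ (\cite{Dr}, \cite[Section~3]{GNW}).
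\item[(Y3)] $\affY/\hbar=U(\fs)$ with $\fs=\mathfrak{L}(\C[s^{\pm1},w])$. Here $x^\pm_{i,r}$ becomes $x_{\pm\alpha_i}s^{\pm\delta_{i0}}w^r$ and $c$ becomes $ds/s$ (\cite[Sections~2 and~4]{GRW}, after~\cite{MRY}).
\item[(Y4)] $\affY|_{\hbar=1}$ is presented by the generators with $r\le1$, the relations $[h_{i,1},h_{j,1}]=0$, the Serre relations of degree zero, and the other relations of degree at most one~\cite[Section~2]{GNW}.
\item[(Y5)] For $\hbar=1$ there is a homomorphism $\Delta_z\colon\affY\to\affY^{\otimes2}(\!(z)\!)$ with $\Delta_z(x^\pm_{i,0})=x^\pm_{i,0}\otimes1+z^{\pm1}\,1\otimes x^\pm_{i,0}$, such that the coefficients of $\Delta_z A(h)-A(h)\otimes1-1\otimes A(h)$ involve only generators with $r=0$~\cite[Section~6]{GNW}.
\item[(Y6)] $\affY|_{\hbar=1}$ has an automorphism which fixes the generators with $r=0$ and sends $A(h)$ to $A(h)+h$. It has integrable modules of positive level, so $c\ne0$~\cite[Sections~2 and~3]{GTL2}.
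\end{enumerate}

\subsection{Deformed double current algebra}

\begin{dfn}
The $\C[\hbar]$-algebra $D$ is generated by the images of Lie algebra homomorphisms from $\g[u]$ and $\g[v]$ which agree on $\g$, the image of a $\g$-equivariant linear map $P\colon\g\to D$, and a central element $Z$. Writing $Q(X)=Xu$ and $K(X)=Xv$, we impose
\begin{equation}\label{eq:D}
[K(X),Q(X')]=P([X,X'])+(X,X')Z+\frac\hbar4\sum_a\{[X,X_a],[X^a,X']\},
\end{equation}
where $\{X_a\}$ and $\{X^a\}$ are dual bases of $\g$.
\end{dfn}

In rank at least three this is the algebra $D_\lambda(\g)$ of \cite{GY,TLY}, with $\lambda=\hbar$. There \eqref{eq:D} is imposed for root vectors whose roots are not opposite. By equivariance this gives \eqref{eq:D} for a unique $Z$, which is central by \cite[Proposition~4.1]{GY}.

The algebra $D$ is bigraded: $K(X)$ has bidegree $(1,0)$, $Q(X)$ has bidegree $(0,1)$, and $P(X)$, $Z$, $\hbar$ have bidegree $(1,1)$. Let $\hD$ be its completion for the total degree. Define $\mathsf h$ by $\sum_{\alpha>0}\alpha(h)\alpha(h')=\mathsf h\,(h,h')$. Then \eqref{eq:D} gives
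\begin{equation}\label{eq:KQ}
[K(h),Q(h')]=\sum_{\alpha>0}\alpha(h)\alpha(h')\,r_\alpha,\qquad r_\alpha=\tfrac\hbar2\kappa_\alpha+\zeta,\qquad\zeta=Z/\mathsf h .
\end{equation}

The next lemma is known in rank at least three. We include a proof which also covers rank two.

\begin{lem}\label{lem:classical}
We have $D/\hbar D=U(L)$.
\end{lem}

\begin{proof}
The algebra $D/\hbar D$ is the enveloping algebra of the Lie algebra $L'$ with the same presentation. There is a surjection $L'\to L$ with $Z\mapsto u\,dv$. In $L'$ the operators $\ad Q(h)$, $\ad K(h')$ commute, and they kill $x_\alpha$ if $\alpha(h)=\alpha(h')=0$. Hence for $a\in\C[u,v]$ the element $x_\alpha(a)=a(\ad Q(\mu),\ad K(\mu))x_\alpha$ is the same for all $\mu\in\h$ with $\alpha(\mu)=1$.

Let $\beta\ne\pm\alpha$. Apply the derivations attached to $\mu$ with $(\alpha(\mu),\beta(\mu))=(1,0)$ and $(0,1)$ to $[x_\alpha,x_\beta]=N_{\alpha\beta}x_{\alpha+\beta}$. We get $[x_\alpha(a),x_\beta(b)]=N_{\alpha\beta}x_{\alpha+\beta}(ab)$. Every root is a sum of two roots. So the Jacobi identity shows that $[x_\alpha(a),x_\alpha(b)]=0$ and that $\ad[x_\alpha(a),x_{-\alpha}(b)]$ preserves each $x_\beta(\C[u,v])$. Thus $L'\to\g[u,v]$ is bijective in nonzero weights. Its kernel is an ideal of weight zero, and is central since the $x_\alpha(a)$ generate $L'$. As $L'$ is perfect, $L'=L$.
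\end{proof}

\subsection{Quantum toroidal algebra}

Put $q=e^{\pi\ii\hbar}$ and $q_i=q^{d_i}$.

\begin{dfn}\label{dfn:U}
The $\hbar$-adically complete algebra $U$ is generated by $\h$, $H_{i,r}$, $E^\pm_{i,k}$ $(i\in\hat I,\ k\in\Z,\ r\in\Z\setminus\{0\})$. The elements of $\h$ and the $H_{i,r}$ commute, and
\begin{gather*}
[h,E^\pm_{j,k}]=\pm\alpha_j(h)E^\pm_{j,k},\qquad [H_{i,r},E^\pm_{j,k}]=\pm\frac{[ra_{ij}]_{q_i}}{r}E^\pm_{j,k+r},\\
[E^+_{i,k},E^-_{j,l}]=\delta_{ij}\frac{\psi^+_{i,k+l}-\psi^-_{i,k+l}}{q_i-q_i^{-1}},\\
E^\pm_{i,k+1}E^\pm_{j,l}-q_i^{\pm a_{ij}}E^\pm_{j,l}E^\pm_{i,k+1}=q_i^{\pm a_{ij}}E^\pm_{i,k}E^\pm_{j,l+1}-E^\pm_{j,l+1}E^\pm_{i,k},\\
\operatorname{Sym}_{k_1,\dots,k_m}\sum_{n=0}^m(-1)^n\begin{bmatrix}m\\n\end{bmatrix}_{q_i}E^\pm_{i,k_1}\cdots E^\pm_{i,k_n}E^\pm_{j,l}E^\pm_{i,k_{n+1}}\cdots E^\pm_{i,k_m}=0
\end{gather*}
for $i\neq j$, $m=1-a_{ij}$ in the last line. Here
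\[
\sum_{r\in\Z}\psi^\pm_{i,r}z^{-r}=q^{\pm h_{\alpha_i}}\exp\Big(\pm(q_i-q_i^{-1})\sum_{r>0}H_{i,\pm r}z^{\mp r}\Big).
\]
\end{dfn}

This is the quantum toroidal algebra with both central charges trivial. The $H_{i,r}$ are polynomials in $q^{\pm h_{\alpha_i}}$ and the $[E^+_{i,k},E^-_{i,0}]$. We eliminate them, and regard each relation as one among $\h$ and the $E^\pm$ of at most two nodes.

The pair $(E^+_{i,k},E^-_{i,-k})$ satisfies the relations of $U_{q_i}(\fsl_2)$. The \emph{quantum Weyl group operator} $T_{i,k}$ is Lusztig's operator $T''_{i,1}$ for this pair~\cite[Section~5.2]{Lu}. It acts on integrable modules. If $w_0$ is a highest weight vector of weight $m$ for the pair and $w_j=(E^-_{i,-k})^{(j)}w_0$, then
\begin{equation}\label{eq:Lusztig}
T_{i,k}w_j=(-1)^{m-j}q_i^{(j+1)(m-j)}w_{m-j}.
\end{equation}

\section{Elliptic Casimir connection}\label{sec:conn}

\subsection{Definition}

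Consider families $\sF=(\sF_\alpha)_{\alpha\in R}$ with $\sF_\alpha\in x^{-1}+\C[[x]]$ and $\sF_{-\alpha}(x)=-\sF_\alpha(-x)$. For $h\in\h$ put
\[
\omega(h;\sF)=-K(h)+\sum_{\alpha>0}\alpha(h)\,\big(\sF_\alpha(x)-x^{-1}\big)\big|_{x=\ad Q(\alpha^\vee)/2}\,(r_\alpha)\in\hD .
\]
The summand is unchanged by $\alpha\mapsto-\alpha$.

\begin{lem}\label{lem:family}
\begin{enumerate}
\item[(i)] For $\mu\in\h$ we have $\Ad(e^{Q(\mu)})\,\omega(h;\sF)=\omega\big(h;(e^{\alpha(\mu)x}\sF_\alpha)_\alpha\big)$.
\item[(ii)] Let $\fl\subset\g$ be a subalgebra containing $\h$. Let $\mathbf F(x)\in\operatorname{End}(\g)[[x]]$ act on each $\g_\alpha$ by $\sF_\alpha-x^{-1}$, and assume that it commutes with $\ad\fl$. Then $h\mapsto\omega(h;\sF)$ extends to an $\fl$-equivariant linear map $\fl\to\hD$.
\end{enumerate}
\end{lem}

\begin{proof}
On the summand for $\alpha$, the operator $\ad Q(\mu)$ is multiplication by $\alpha(\mu)x$. By \eqref{eq:KQ}, conjugation of $-K(h)$ adds $(e^{\alpha(\mu)x}-1)/x$ to the series in that summand. This gives (i).

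Define a $\g$-equivariant map $\mathsf m\colon(\g\otimes\g)[[x]]\to\hD$ by
\[
\mathsf m\big((X\otimes X')x^n\big)=\sum_{a+b=n}(-1)^b\binom na\{Xu^a,X'u^b\}.
\]
The extension in (ii) is
\[
X\mapsto-K(X)+\frac\hbar4\sum_a\mathsf m\big(\mathbf F(x)[X,X_a]\otimes X^a\big)+\frac\zeta2\tr\big(\mathbf F(0)\ad X\big).\qedhere
\]
\end{proof}

Fix $\tau$ with $\Im\tau>0$. Let $\vartheta$ be the odd theta function with $\vartheta'(0)=1$, and put $\sF(z,x|\tau)=\vartheta(z+x)/\vartheta(z)\vartheta(x)$. This function is $1$-periodic in $z$, has a simple pole with residue $1$ at $z=0$, and satisfies
\begin{equation}\label{eq:theta}
\sF(z+\tau,x|\tau)=e^{-2\pi\ii x}\sF(z,x|\tau),\qquad \sF\big(\tfrac z\tau,\tfrac x\tau\big|{-\tfrac1\tau}\big)=\tau e^{2\pi\ii zx/\tau}\sF(z,x|\tau).
\end{equation}
By the residue theorem its mean value along a horizontal line in $0<\Im z<\Im\tau$ is
\[
\sG(x)=\frac{2\pi\ii}{e^{2\pi\ii x}-1}=\pi\cot\pi x-\pi\ii .
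\]
We also write $\sG$ for the family with $\sG_\alpha=\sG$ for $\alpha>0$ and $\sG_\alpha=e^{2\pi\ii x}\sG$ for $\alpha<0$.

\begin{dfn}[\cite{TLY}]
The \emph{elliptic Casimir connection} on $\h$ is $d-\omega$, where the value of the $1$-form $\omega$ at the point $z$ on the vector $h$ is
\[
\omega_z(h)=\omega\big(h;(\sF(\alpha(z),x|\tau))_\alpha\big).
\]
\end{dfn}

It is holomorphic on the complement $\h_{\rm reg}$ of the hyperplanes $\alpha+n\tau+k=0$ $(n,k\in\Z)$. The following notion describes its poles.

\begin{dfn}
Let $\cH=\{\ell=0\}$ be a hyperplane and fix a homomorphism $\fsl_2^\alpha\to\cA$. An $\cA$-valued $1$-form is \emph{of Casimir type along $\cH$} if near generic points of $\cH$ it equals $r\,d\ell/\ell+\omega'$, where $r-\frac\hbar2\kappa_\alpha$ is a central constant, $\omega'$ is holomorphic, and the pull-back of $\omega'$ to $\cH$ commutes with $\fsl_2^\alpha$.
\end{dfn}

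\begin{lem}\label{lem:type}
The form $\omega$ is of Casimir type along $\alpha+n\tau+k=0$ for the homomorphism $x_{\pm\alpha}\mapsto x_{\pm\alpha}e^{\pm2\pi\ii nu}$. The central constant is $\zeta$.
\end{lem}

\begin{proof}
Conjugate by $e^{2\pi\ii Q(\mu)}$ with $\alpha(\mu)=-n$. The homomorphism becomes the inclusion, and the family becomes $e^{2\pi\ii\beta(\mu)x}\sF(\beta(z),x)$. By \eqref{eq:theta} its member $\beta=\alpha$ has residue $1$. On the hyperplane the members with $\beta\neq\pm\alpha$ are constant along $\alpha$-strings. The members $\beta=\pm\alpha$ do not contribute if $\alpha(h)=0$, so we may replace them by $x^{-1}$. Now apply Lemma~\ref{lem:family}(ii) to $\fl=\h+\fsl_2^\alpha$.
\end{proof}

\subsection{Flatness}

Flatness is proved in~\cite{TLY} through a generalization of the universal KZB connection of~\cite{CEE}. We give a direct argument.

\begin{prop}\label{prop:flat}
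The connection $d-\omega$ is flat, and the elements $\omega(h;\sG)$ commute with each other.
\end{prop}

\begin{proof}
Clearly $d\omega=0$. Put $\Omega(z)=[\omega_z(h),\omega_z(h')]$. To study it along a hyperplane for the root $\alpha$ we may assume $\alpha(h)=0$, and then Lemma~\ref{lem:type} shows that there is no pole. Thus $\Omega$ is entire. For $\nu\in Q^\vee$ it satisfies $\Omega(z+\nu)=\Omega(z)$ and $\Omega(z+\tau\nu)=\Ad(e^{-2\pi\ii Q(\nu)})\Omega(z)$. The last operator is unipotent, so the nonconstant Fourier coefficients vanish and $\Omega$ is constant.

Average $\Omega$ over real translations, at a point with $0<\Im\alpha(z)<\Im\tau$ for all $\alpha>0$. The terms containing the same root twice cancel, and distinct positive roots are linearly independent. We obtain $\Omega=[\omega(h;\sG),\omega(h';\sG)]$. In particular $\Omega$ does not depend on $\tau$.

Let $\sigma$ be the automorphism acting by $\tau^{a-b}$ in bidegree $(a,b)$. By \eqref{eq:theta} and Lemma~\ref{lem:family}(i), it sends $\omega_{z/\tau}(h)$ for the modulus $-1/\tau$ to $\tau\Ad(e^{2\pi\ii Q(z)/\tau})\omega_z(h)$. Taking commutators and letting $z\to0$, we get $\sigma\Omega=\tau^2\Omega$ for all $\tau$. The components of $\Omega$ have bidegrees $(2,b)$, so only $b=0$ occurs. Hence $\Omega=[K(h),K(h')]=0$.
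\end{proof}

\subsection{Braid group action}

We call a finite-dimensional $D$-module $V$ \emph{nilpotent} if all elements of large degree act by zero. Then $\hD$ acts on $V$. Examples are the modules $(D/D_{\ge n})\otimes_{U(\g)}V_0$ with $\dim V_0<\infty$. By Theorem~\ref{thm:PBW} they separate the elements of $\hD$.

Put $a_i=\alpha_i+\delta_{i0}\tau$ for $i\in\hat I$, and
\[
\cT=\{z\in\h\mid\Im a_i(z)>0\text{ for all }i\in\hat I\},\qquad\cH_{i,k}=\{a_i+k=0\}.
\]
The domain $\cT$ is convex and lies in $\h_{\rm reg}$. Let $e_i,f_i\in\hD$ be the images of $e,f$ under the homomorphism of Lemma~\ref{lem:type} for $\cH_{i,k}$. Put $\tilde s_i=\exp(e_i)\exp(-f_i)\exp(e_i)$.

The $\tilde s_i$ $(i\in I)$ generate the Tits group $\widetilde W$. It is an extension of $W$ by a finite group, the \emph{sign group}, which acts on weight spaces by signs. Let $\nu+\tau\nu'$ $(\nu,\nu'\in Q^\vee)$ act on $\h$ by translation and on $V$ by $e^{-2\pi\ii Q(\nu')}$. Then $\widetilde W\ltimes(Q^\vee+\tau Q^\vee)$ acts on $\h_{\rm reg}\times V$ and preserves the connection. Let $B$ be the group of pairs consisting of an element of this group and a lift of its action to the universal cover of $\h_{\rm reg}$. It is an extension by the sign group of the \emph{elliptic braid group}, the orbifold fundamental group of $\h_{\rm reg}/(W\ltimes(Q^\vee+\tau Q^\vee))$.

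Fix a lift of $\cT$ to the cover. Then $B$ acts on the space $\Sol(V)$ of flat $V$-valued sections over $\cT$. This is the \emph{monodromy action}. Let $s_{i,k}$ be the reflection in $\cH_{i,k}$, and let $b_{i,k}\in B$ be the element given by
\[
(b_{i,k}\psi)(z)=\tilde s_i\,\psi(s_{i,k}z),
\]
where $\psi$ is continued from $\cT$ along a counterclockwise half-turn around $\cH_{i,k}$.

\begin{lem}
The group $B$ is generated by the $b_{i,k}$ and the sign group.
\end{lem}

\begin{proof}
The translates of $\cT$ are the components of the complement of the real hypersurfaces $\Im(\alpha+n\tau)=0$. A generic path in $\h_{\rm reg}$ leaves $\cT$ through one of the convex pieces $-1<a_i+k<0$ of its boundary, and in the cover it enters $b_{i,k}^{-1}\cT$. So $B$ is generated by the $b_{i,k}$ and the stabilizer of $\cT$, which is the product of $Q^\vee$ and the sign group. The same piece leads to $b_{i,k+1}\cT$. Hence $b_{i,k}b_{i,k+1}$ is the translation by $\pm\alpha_i^\vee$ in the stabilizer, up to the sign group.
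\end{proof}

Let $\cF$ be the algebra of $\hD$-valued solutions of $dX=[\omega,X]$ on $\cT$. It acts on $\Sol(V)$. Evaluation at any point of $\cT$ identifies $\cF$ with $\hD$ and $\Sol(V)$ with $V$. Let $\mathcal J\subset U$ be the kernel of the homomorphism $U\to U(\g)$ given by $\hbar\mapsto0$ and $E^\pm_{i,k}\mapsto d_i^{-1/2}x_{\pm\alpha_i}$. Put $U_{\ge n}=\sum_{2a+b\ge n}\hbar^a\mathcal J^b$.

\begin{thm}\label{thm:main}
There is a homomorphism $\Phi\colon U\to\cF\cong\hD$ of $\C[[\hbar]]$-algebras, equal to the identity on $\h$, with the following properties.
\begin{enumerate}
\item[(i)] For every nilpotent module $V$, $i\in\hat I$ and $k\in\Z$, we have
\[
b_{i,k}=e^{\pi\ii\zeta}\,T_{i,k}\qquad\text{on }\Sol(V).
\]
\item[(ii)] $\Phi$ is injective and induces isomorphisms $U/U_{\ge n}\cong D/D_{\ge n}$ for all $n$. In particular $\varprojlim U/U_{\ge n}\cong\hD$ and $\gr U\cong D$.
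\end{enumerate}
\end{thm}

The central factor $e^{\pi\ii\zeta}$ comes from the summand $\zeta\,d\log\prod_{\alpha>0}\vartheta(\alpha)$ of $\omega$. The map $\Phi$ is defined in \eqref{eq:Phi}.

\section{PBW theorem}\label{sec:PBW}

This section is devoted to the following theorem.

\begin{thm}\label{thm:PBW}
The algebra $D$ is free over $\C[\hbar]$. Hence the ordered monomials in homogeneous lifts of a homogeneous basis of $L$ form a $\C[\hbar]$-basis of $D$.
\end{thm}

We use homomorphisms between $D$ and $\affY$ in both directions.

\subsection{Homomorphism to the affine Yangian}

In type A the following map is due to Guay~\cite{G05,G07}.

\begin{prop}\label{prop:j}
There is a homomorphism $\jmath\colon D\to\affY$ which is the identity on $\g$ and satisfies
\begin{gather*}
Q(x_{-\theta})\mapsto x^+_{0,0},\qquad K(x_\theta)\mapsto-x^-_{0,1},\\
P(X)\mapsto-J(X)-\hbar cX,\qquad Z\mapsto A(c)+\tfrac\hbar2c^2.
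\end{gather*}
Modulo $\hbar$ it restricts to an injection $L\to\fs$.
\end{prop}

\begin{proof}
By the Gabber--Kac theorem~\cite[Theorem~9.11]{Kac}, $\g[v]$ is generated by $\g$ and a vector of weight $\theta$, subject to the relations that this vector commutes with the $x_{\alpha_i}$ $(i\in I)$ and satisfies the affine Serre relations with the $x_{-\alpha_i}$. The element $-x^-_{0,1}$ satisfies these relations. This defines $\jmath$ on $\g[v]$, and $\g[u]$ is treated similarly.

Both sides of \eqref{eq:D} are equivariant in $X\otimes X'$, and $x_\theta\otimes x_{-\theta}$ generates $\g\otimes\g$. So it suffices to check this one case. The operator $\ad x_\theta\ad x_{-\theta}$ is $(\theta,\alpha)$ on $\g_\alpha$ for $\alpha>0$, is zero for $\alpha<0$, and sends $h$ to $\theta(h)h_\theta$. Hence the last term of \eqref{eq:D} is $\frac\hbar4\sum_{\alpha>0}(\theta,\alpha)\kappa_\alpha+\frac\hbar2h_\theta^2$. By (Y2) the left-hand side maps to
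\[
h_{0,1}=A(c)-J(h_\theta)+\frac\hbar4\sum_{\alpha>0}(\theta,\alpha)\kappa_\alpha+\frac\hbar2(c-h_\theta)^2,
\]
which is the image of the right-hand side. Modulo $\hbar$ the map is induced by $u\mapsto s$, $v\mapsto-w/s$. This substitution is injective on functions and on $2$-forms.
\end{proof}

\subsection{Homomorphism from the affine Yangian}

Let $\bar D$ be the quotient of $D$ by its $\hbar$-torsion. The next map extends a homomorphism from $Y(\g)$ constructed in~\cite{TLY}, up to normalization.

\begin{prop}\label{prop:iota}
There is a homomorphism $\iota\colon\affY\to\prod_n\bar D_n$ such that
\[
x^\pm_{i,0}\mapsto x_{\pm\alpha_i}e^{\pm2\pi\ii\delta_{i0}u},\qquad A(h_{i,0})\mapsto\frac1{2\pi\ii}\,\omega(h_{\alpha_i};\sG)+d_i\zeta\qquad(i\in\hat I).
\]
\end{prop}

\begin{proof}
Define the image of $x^\pm_{i,1}$ by \eqref{eq:shift} with $h=h_{i,0}$. The target has no torsion, so by homogeneity it suffices to check the relations in (Y4). Those of degree zero are clear, and $[h_{i,1},h_{j,1}]=0$ follows from Proposition~\ref{prop:flat}.

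Each relation of degree one involves at most two nodes $i\ne j$. Choose $\mu$ in the closed fundamental alcove such that $\alpha_l(\mu)+\delta_{l0}=0$ exactly for $l=i,j$. Then $R_\mu=\{\alpha\mid\alpha(\mu)\in\Z\}$ is a root system with base $\alpha_i,\alpha_j$. Its set $R_\mu^+$ of positive roots consists of the $\alpha>0$ with $\alpha(\mu)=0$ and the $\alpha<0$ with $\alpha(\mu)=-1$. Let $\fl\subset\g$ be the corresponding semisimple subalgebra.

Conjugate by $e^{2\pi\ii Q(\mu)}$. For $l=i,j$ the image of $x^\pm_{l,0}$ becomes $x_{\pm\alpha_l}$. For $\alpha\notin R_\mu$ the series $\sG_\alpha$ becomes $e^{2\pi\ii\langle\alpha(\mu)\rangle x}\sG$, where $\langle\ \rangle$ is the fractional part. For $\alpha\in R_\mu^+$ it becomes $\pi\cot\pi x-\pi\ii$. If we use $\pi\cot\pi x$ on $R_\mu$ instead, the family depends only on $\alpha(\mu)$ modulo $\Z$, and Lemma~\ref{lem:family}(ii) applies to $\h+\fl$. So there is an equivariant map $J'$ on $\fl$ such that the image of $A(h_{l,0})$ becomes
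\[
J'(h_{\alpha_l})-\frac12\sum_{\alpha\in R_\mu^+}(\alpha,\alpha_l)r_\alpha+d_l\zeta=J'(h_{\alpha_l})-\frac\hbar4\sum_{\alpha\in R^+_\mu}(\alpha,\alpha_l)\kappa_\alpha .
\]
By equivariance each relation of degree one now takes the form $J'(X)+\hbar y=0$, with $X\in\fl$ and $y\in U(\fl)$ independent of $J'$. By (Y2) it holds in $Y(\fl)$ with $J$ in place of $J'$. Hence $X=0$ and $y=0$ by (Y1).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:PBW}}

Let $N_D\subset U(L)$ and $N_Y\subset U(\fs)$ be the images modulo $\hbar$ of the torsion ideals of $D$ and $\affY$. It is enough to show $N_D=0$. Indeed, the torsion ideal of $D$ is then graded and divisible by $\hbar$, hence zero.

\emph{Step 1: $N_D\cap L=0$.} The algebra $D$ has a $\C[\hbar]$-linear derivation $\partial_u$ with $Q(X)\mapsto X$ and $P(X)\mapsto K(X)$ which kills $\g[v]$ and $Z$. There is a similar derivation $\partial_v$. So $N_D\cap L$ is a graded ideal of $L$ stable under both. Suppose that it is nonzero. An element of lowest degree is killed by $\partial_u$ and $\partial_v$, so it lies in $\g$ or in $\C Z$. In both cases $Z\in N_D$. Thus $Z-\hbar y$ is torsion for some $y\in U(\g)$. Applying $\jmath$ and putting $\hbar=1$, we get $A(c)+c^2/2=y$. The automorphism in (Y6) then gives $c=0$, a contradiction.

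\emph{Step 2: $N_Y\cap\fs=0$.} The reduction of $\iota$ modulo $\hbar$ kills $N_Y$. By Step~1, $\hat L$ embeds in its target. Its restriction to $\fs$ is the map $\fs\to\hat L$ induced by $s\mapsto e^{2\pi\ii u}$, $w\mapsto-v/2\pi\ii$. The kernel consists of the classes of closed $1$-forms, so it is $\C c$. Finally $c\notin N_Y$ by (Y6).

\emph{Step 3: $N_Y=0$.} The algebra $U(\fs)/N_Y$ is the associated graded algebra of $\affY|_{\hbar=1}$. By (Y5) and \eqref{eq:shift}, $\Delta_z$ preserves the filtrations. Its associated graded map takes values in Laurent polynomials in $z$, and at $z=1$ it is induced by the standard coproduct of $U(\fs)$. So $N_Y$ is a coideal. A nonzero element of minimal PBW degree in a coideal is primitive, and hence lies in $\fs$. By Step~2 there is no such element.

\emph{Step 4.} By Proposition~\ref{prop:j}, $U(L)$ embeds in $U(\fs)$ and $N_D$ maps into $N_Y$. Hence $N_D=0$. \qed

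\begin{rem}
For simply laced $\g$ the equality $N_Y=0$ is the theorem of \cite{GRW,YZ}. The delicate elements in Step~2 are the classes $s^mdw$, of degree one and weight $m\delta$. In type A, Kodera~\cite{Ko} detects elements of this degree and weight by the evaluation map. Here $\iota$ plays the role of that map.
\end{rem}

\section{Wall homomorphisms}\label{sec:wall}

\subsection{Local solutions}

\begin{lem}\label{lem:local}
Let $d-\omega$ be a flat $\cA$-valued connection near $0\in\C^n$. Assume $\omega=\omega_0+\omega'$, where $\omega'$ is holomorphic and $\omega_0=\sum_jr_j\,d\ell_j/\ell_j$, with constants $r_j$ and pairwise non-proportional linear forms $\ell_j$. Then there is a unique holomorphic $\Theta$ with
\[
\Theta(0)=1,\qquad d\Theta=\omega\Theta-\Theta\omega_0 .
\]
If $\omega$ is of Casimir type along $\ell_j=0$, then the restriction of $\Theta$ to this hyperplane commutes with the corresponding $\fsl_2^\alpha$.
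\end{lem}

\begin{proof}
Let $\mathsf e$ be the Euler vector field and $r=\sum r_j$. The equation
\begin{equation}\label{eq:Euler}
\mathsf e\,\Theta=(r+\omega'(\mathsf e))\Theta-\Theta r,\qquad\Theta(0)=1,
\end{equation}
has a unique solution, because in each degree the right-hand side is known by induction and vanishes at $0$. The form $\tilde\omega=\Theta^{-1}\omega\Theta-\Theta^{-1}d\Theta$ is flat and $\tilde\omega(\mathsf e)=r$. Hence its Lie derivative along $\mathsf e$ is $[r,\tilde\omega]$. Since $m-\ad r$ is invertible for $m>0$, the form $\tilde\omega$ equals its dilation invariant part $\omega_0$.

On $\ell_j=0$ we have $[r_j,\Theta]=0$, as $d\Theta$ has no pole. So \eqref{eq:Euler} holds there with $r-r_j$ in place of $r$. By assumption $r-r_j+\omega'(\mathsf e)$ commutes with $\fsl_2^\alpha$ on the hyperplane, and so does its value $r-r_j$ at $0$. For $X\in\fsl_2^\alpha$, the function $[X,\Theta]$ solves the same differential equation and vanishes at $0$. Therefore it is zero.
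\end{proof}

Let $d-\omega$ be flat and of Casimir type along $\cH=\{\ell=0\}$, with residue $r$. Fix a branch of $\log\ell$ near a generic point of $\cH$. A \emph{wall solution} is an invertible solution $\Psi_\cH=\Theta\,\ell^{\,r}$ of $d\Psi=\omega\Psi$ such that $\Theta$ is holomorphic and $\Theta|_\cH$ commutes with $\fsl_2^\alpha$. One exists by Lemma~\ref{lem:local}. Suppose that $\Theta_2\ell^r=\Theta_1\ell^rg$ are two of them. Then $\ell^rg\ell^{-r}=\Theta_1^{-1}\Theta_2$ is holomorphic, and is polynomial in $\log\ell$ in each degree. So it equals $g$, and $g$ commutes with $\fsl_2^\alpha$. Hence
\[
\varphi_\cH(X)=\Psi_\cH X\Psi_\cH^{-1}\qquad(X\in U(\fsl_2)[[\hbar]])
\]
does not depend on the wall solution. We call $\varphi_\cH$ the \emph{wall homomorphism}. It takes values in solutions of $dX=[\omega,X]$, and it does not change when the point moves in the generic part of $\cH$.

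For the elliptic connection and $\cH_{i,k}$ we take $\ell=-2\pi\ii(a_i+k)$, which has positive real part on $\cT$, and the principal branch. We take the point in the convex set $\{z\in\cH_{i,k}\mid\Im a_l(z)>0\text{ for }l\ne i\}$. This defines $\varphi_{i,k}\colon U(\fsl_2)[[\hbar]]\to\cF$.

\subsection{Trigonometric connection}\label{ss:trig}

Let $\fl$ be simple of rank at most two, with Cartan subalgebra $\fa$ and simple roots $\alpha_i$. Let $\hY(\fl)$ be the graded completion of $Y(\fl)$. In this subsection and in the appendix, $u$ is a complex variable. Put
\begin{gather*}
\xi_i(u)=1+\hbar\sum_{r\ge0}h_{i,r}u^{-r-1},\qquad x_i^\pm(u)=\hbar\sum_{r\ge0}x^\pm_{i,r}u^{-r-1},\\
g_i^\pm(u)=\lim_{N\to\infty}N^{\mp\hbar h_{i,0}}\prod_{n=1}^N\xi_i(u\pm n),\\
\cE^\pm_{i,k}=q_i^{\pm1/2}\,\frac{\sqrt{d_i}\,\Gamma(d_i\hbar)}{2\pi\ii}\oint_{|u|=1/2}e^{2\pi\ii ku}\,x_i^\pm(u)\,g_i^\mp(u)\,du .
\end{gather*}
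Computed degree by degree, the last formula defines an element of $\hY(\fl)$.

Let $V$ be a finite-dimensional module with $\hbar=1$. Let $V_\lambda$ be the module in which the action of an element of degree $n$ is multiplied by $\lambda^n$. On $V_\lambda$ the series $\xi_i(u)$, $x_i^\pm(u)$ are rational functions with poles of size $O(\lambda)$. For small $\lambda$ the formula defines an operator which is holomorphic in $\lambda$, and its Taylor series is the action of $\cE^\pm_{i,k}$.

\begin{prop}[\cite{GTL2}]\label{prop:GTL}
The elements $\cE^\pm_{i,k}$ satisfy the relations of Definition~\ref{dfn:U} for the nodes of $\fl$.
\end{prop}

\begin{proof}
Assume that $\hbar\notin\mathbb Q$ and that no two poles of any $x_i^\pm(u)$ on a finite-dimensional module differ by a nonzero integer. The theorem of \cite[Section~5]{GTL2} states that the operators
\[
\frac{\sqrt{d_i}\,\Gamma(d_i\hbar)}{2\pi\ii}\oint e^{2\pi\ii ku}g_i^\pm(u)x_i^\pm(u)\,du
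\]
satisfy these relations. Here the contour encloses the poles of $x_i^\pm(u)$ and none of their translates by nonzero integers. Our formula is obtained by applying the anti-involutions $x^+_{i,r}\leftrightarrow x^-_{i,r}$ and $E^+_{i,k}\leftrightarrow E^-_{i,k}$, and rescaling by $q_i^{\pm1/2}$. So the relations hold on $V_\lambda$ for small $\lambda\notin\mathbb Q$. Expand in $\lambda$ and use (Y1).
\end{proof}

The trigonometric Casimir connection on $\fa$ is $d-\omega^{\rm trig}$, where
\begin{align*}
\omega^{\rm trig}_z(h)&=2\pi\ii\Big(A(h)+\frac\hbar2\sum_{\alpha>0}\alpha(h)\frac{e^{2\pi\ii\alpha(z)}}{e^{2\pi\ii\alpha(z)}-1}\kappa_\alpha\Big)\\
&=2\pi\ii J(h)+\frac{\pi\hbar}2\sum_{\alpha>0}\alpha(h)\cot(\pi\alpha(z))\,\kappa_\alpha .
\end{align*}
This form is closed and its values at each point commute~\cite{TL11}, so the connection is flat. The second expression shows that it is of Casimir type along every hyperplane $\alpha+k=0$, since the sum of the $\kappa_\beta$ over an $\alpha$-string commutes with $\fsl_2^\alpha$.

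On the domain $\{\Im\alpha_i>0\text{ for all }i\}$ we define $\varphi_{i,k}$ as before, with $\ell=-2\pi\ii(\alpha_i+k)$. Lemma~\ref{lem:local}, in the coordinates $e^{2\pi\ii\alpha_i}$, gives a solution $\Psi=\Theta\,e^{2\pi\ii A(z)}$ on this domain. Here $\Theta$ is holomorphic in these coordinates and equals $1$ at the origin.

First let $\fl=\fsl_2$, and drop the index $i$. Put $\kappa=ef+fe$ and $\tilde s=\exp(e)\exp(-f)\exp(e)$. Let $\Psi_0$ be the wall solution at $\alpha=0$ whose holomorphic factor equals $1$ there, and put $C=\Psi_0^{-1}\Psi$. The \emph{evaluation map} $\ev\colon Y(\fsl_2)\to U(\fsl_2)[\hbar]$ is the homomorphism which is the identity on $\fsl_2$ and kills the image of $J$. Define
\[
E^\pm=\ev(\cE^\pm_0)\in U(\fsl_2)[[\hbar]].
\]
Modulo $\hbar$ these are $e$ and $f$. The following is proved in Appendix~\ref{app}.

\begin{prop}\label{prop:rankone}
\begin{enumerate}
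\item[(i)] On finite-dimensional modules, the operator \eqref{eq:Lusztig} for the pair $(E^+,E^-)$ is $\tilde s\,q^{\kappa/2}$.
\item[(ii)] We have $C\cE_0^\pm C^{-1}=E^\pm$ in $\hY(\fsl_2)$.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:trig}
For $\fl$ of rank two we have $\varphi_{i,k}(E^\pm)=\Psi\,\cE^\pm_{i,\pm k}\Psi^{-1}$.
\end{prop}

\begin{proof}
Let $j$ be the other node. Write $z=y\alpha_i^\vee/4\pi\ii+z'$ with $\alpha_i(z')=0$, and put $\eta=e^{2\pi\ii\alpha_j(z')}$. For bounded $y$, the differential equation in $y$ depends holomorphically on $\eta$ near $0$. At $\eta=0$ it is the equation for the copy of $Y(\fsl_2)$ at the node $i$. Consider its solution $\Psi e^{-2\pi\ii A(z')}$ and its normalized wall solution at $y=0$. Both are holomorphic at $\eta=0$, where they become the two rank one solutions.

Let $X$ be the constant $\Psi^{-1}\varphi_{i,0}(E^\pm)\Psi$. It follows that $\Ad(e^{2\pi\ii A(z')})X$ is holomorphic at $\eta=0$, with value $C^{-1}E^\pm C=\cE^\pm_{i,0}$. It is also polynomial in $z'$ in each degree, so it is constant. Thus $X=\cE^\pm_{i,0}$.

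The connection is invariant under translation by the fundamental coweight $\varpi_i$. Hence $\varphi_{i,k}(E^\pm)(z)=\varphi_{i,0}(E^\pm)(z+k\varpi_i)$ and $\Psi(z+k\varpi_i)=\Psi(z)e^{2\pi\ii kA(\varpi_i)}$. By \eqref{eq:shift}, conjugation by the last factor sends $\cE^\pm_{i,0}$ to $\cE^\pm_{i,\pm k}$.
\end{proof}

\subsection{Transfer of relations}

Let $\fl$ be simple of rank two. For $\varepsilon>0$ put
\[
O=\{z\in\fa\mid|\Im z|<\varepsilon\},\qquad O^+=\{z\in O\mid\Im\alpha_i(z)>0\text{ for all }i\}.
\]

\begin{prop}\label{prop:transfer}
Let $\cA$ be a completed graded $\C[\hbar]$-algebra with $\deg\hbar>0$, equipped with a homomorphism $\fl\to\cA$. Let $d-\omega$ be a flat $\cA$-valued connection on $O$ which commutes with $\fa$, is holomorphic outside the hyperplanes $\alpha+k=0$, and is of Casimir type along each of them for $\fsl_2^\alpha\subset\fl$. Then the sections $E^\pm_{i,\pm k}=\varphi_{i,k}(E^\pm)$ over $O^+$ satisfy the relations of Definition~\ref{dfn:U} for the nodes of $\fl$.
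\end{prop}

\begin{proof}
Let $\cF_\omega\cong\cA$ be the algebra of solutions of $dX=[\omega,X]$ on $O^+$. The hyperplanes cut the real plane $\fa_{\mathbb R}$ into triangular alcoves, and this plane lies in the closure of $O^+$. An edge $\epsilon$ lies in a hyperplane $\alpha+k=0$ with $\alpha>0$. Take an interior point of $\epsilon$, the function $\ell=-2\pi\ii(\alpha+k)$, and the principal branch on $O^+$. This gives a wall homomorphism $\varphi_\epsilon$ to $\cF_\omega$. If $\alpha=\alpha_i$, it is $\varphi_{i,k}$.

\emph{Step 1: vertices.} For a vertex $p$ put $\fl_p=\fa+\sum_{\alpha(p)\in\Z}\fl_\alpha$. The rational Casimir form
\[
\omega_p=\frac\hbar2\sum_{\alpha>0,\ \alpha(p)\in\Z}\kappa_\alpha\,d\log(\alpha-\alpha(p))
\]
is flat~\cite{MTL} and of Casimir type along its poles. Let $\cU_p\cong U(\fl_p)[[\hbar]]$ be its algebra of solutions of $dX=[\omega_p,X]$ on $O^+$. Each edge $\epsilon$ at $p$ gives a wall homomorphism $\varphi_{\epsilon,p}$ to $\cU_p$. Modulo $\hbar$ it is the inclusion of $\fsl_2^\alpha$ into $\fl_p$. These data do not depend on $\omega$.

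Near $p$, the form $\omega$ differs from $\omega_p$ by central logarithmic terms and a holomorphic form. Let $\Theta$ be given by Lemma~\ref{lem:local}. Then $\Ad\Theta$ defines a homomorphism $\pi_p\colon\cU_p\to\cF_\omega$, which is the identity on $\fa$. By the last assertion of that lemma, $\Theta$ carries wall solutions of $\omega_p$ to wall solutions of $\omega$, up to a central factor. Hence $\pi_p\varphi_{\epsilon,p}=\varphi_\epsilon$.

\emph{Step 2: gluing.} Take the free product of all the $\cU_p$ over $\C[[\hbar]]$. Identify the copies of $\fa$, and impose $\varphi_{\epsilon,p}=\varphi_{\epsilon,p'}$ for every edge $\epsilon=[p,p']$. Let $\cU$ be the $\hbar$-adic completion of the result. By Step~1 every $\omega$ as in the statement gives a homomorphism $\pi_\omega\colon\cU\to\cF_\omega$. The elements $\varphi_{i,k}(E^\pm)$ are the images of elements of $\cU$ which do not depend on $\omega$. By Propositions~\ref{prop:GTL} and~\ref{prop:trig}, it is enough to prove that $\pi_\omega$ is injective for $\omega=\omega^{\rm trig}$.

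\emph{Step 3: injectivity.} The Lie algebra $\fl_p$ is generated by the copies of $\fsl_2$ for the two edges at $p$ of any one alcove. If two alcoves share an edge, each edge of the second contains a vertex of the first. By induction along galleries, $\cU/\hbar$ is generated by the three copies of $\fsl_2$ for the fundamental alcove. Any two of them lie in a common $\fl_p$, so they satisfy the affine Chevalley--Serre relations at level zero. By the Gabber--Kac theorem, $\cU/\hbar$ is a quotient of $U(\fl[t^{\pm1}])$.

Modulo $\hbar$ we have $\omega^{\rm trig}_z(h)=2\pi\ii\,hw$. So in the frame $\Psi$, the wall homomorphism for $\alpha+k=0$ sends $x_{\pm\alpha}$ to $x_{\pm\alpha}e^{\pm2\pi\ii kw}$. The composite
\[
U(\fl[t^{\pm1}])\to\cU/\hbar\to\hY(\fl)/\hbar
\]
is therefore induced by $t\mapsto e^{2\pi\ii w}$. It is injective by the classical PBW theorem. Thus the kernel of $\pi_\omega$ lies in $\hbar\,\cU$. Since $\hY(\fl)$ has no torsion, the kernel lies in $\bigcap_n\hbar^n\cU=0$.
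\end{proof}

\section{Monodromy}\label{sec:proof}

We return to the elliptic connection and prove Theorem~\ref{thm:main}.

\subsection{Construction of the homomorphism}

Define $\Phi(h)=h$ for $h\in\h$ and
\begin{equation}\label{eq:Phi}
\Phi(E^\pm_{i,\pm k})=\varphi_{i,k}(E^\pm)\qquad(i\in\hat I,\ k\in\Z).
\end{equation}
These elements have the correct weights, because $\omega$ commutes with $\h$.

Fix $i\ne j$, and take $\mu$ and $\fl$ as in the proof of Proposition~\ref{prop:iota}. Let $\fa=\fl\cap\h$. Restrict the connection to $\tau\mu+O$ and conjugate it by $e^{2\pi\ii Q(\mu)}$. For small $\varepsilon$ we have $\tau\mu+O^+\subset\cT$, and the only poles in $O$ are the hyperplanes $\alpha+k=0$ with $\alpha\in R_\mu$. By Lemma~\ref{lem:type} the new connection is of Casimir type along them for $\fsl_2^\alpha\subset\fl$. We have $a_l(\tau\mu+z)=\alpha_l(z)$ for $l=i,j$, and wall solutions restrict to wall solutions. So the maps $\varphi_{l,k}$ of the new connection are the conjugated restrictions of the original ones.

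If $i$ and $j$ are adjacent, Proposition~\ref{prop:transfer} gives all relations involving only these nodes. This covers the relations for a single node, since every node has a neighbor.

If they are not adjacent, then $\fl=\fsl_2\times\fsl_2$. Apply Lemma~\ref{lem:local} at the point $\alpha_i+k=\alpha_j+k'=0$. We obtain a solution $\Theta\,\ell_i^{r_i}\ell_j^{r_j}$, which is a wall solution for both hyperplanes. Hence the images of $\varphi_{i,k}$ and $\varphi_{j,k'}$ commute. This gives the remaining relations, so $\Phi$ is a homomorphism.

\subsection{Proof of Theorem~\ref{thm:main}(i)}

Let $\Psi_\cH=\Theta\,\ell^r$ be the wall solution with $\Theta(p)=1$, at a point $p\in\cH_{i,k}$ used to define $\varphi_{i,k}$. The reflection $s_{i,k}$ fixes $p$, and $\tilde s_i$ commutes with $r$. By the uniqueness in Lemma~\ref{lem:local}, we have $\tilde s_i\Theta(s_{i,k}z)\tilde s_i^{-1}=\Theta(z)$. The half-turn adds $\pi\ii$ to $\log\ell$. So for $w\in V$,
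\[
b_{i,k}(\Psi_\cH w)=\Psi_\cH\,\tilde s_ie^{\pi\ii r}w=e^{\pi\ii\zeta}\,\Psi_\cH\,\tilde s_i\,q_i^{(e_if_i+f_ie_i)/2}w .
\]
By \eqref{eq:Phi}, the map $w\mapsto\Psi_\cH w$ intertwines $E^\pm$ with $E^\pm_{i,\pm k}$. Hence the right-hand side is $e^{\pi\ii\zeta}T_{i,k}(\Psi_\cH w)$ by Proposition~\ref{prop:rankone}(i). \qed

\subsection{Proof of Theorem~\ref{thm:main}(ii)}

Fix $z_0\in\cT$ and identify $\cF$ with $\hD$ by $X\mapsto\Ad(e^{K(z_0)})X(z_0)$. Let $\ft$ be the quotient of $\mathfrak L(\C[s^{\pm1},t^{\pm1}])$ by the span of $ds/s$ and $dt/t$. By the presentation of toroidal Lie algebras in~\cite{MRY}, $U/\hbar U$ is a quotient of $U(\ft)$. Here $E^\pm_{i,k}$ corresponds to $d_i^{-1/2}x_{\pm\alpha_i}s^{\pm\delta_{i0}}t^k$.

Modulo $\hbar$, $\omega_z(h)$ is $-K(h)$ plus a central term. So $e^{-K(z-p)}$ is a wall solution at $p$, up to a central factor. It follows that the reduction $\Phi_0$ of $\Phi$ modulo $\hbar$ is given by the map $\ft\to\hat L$ induced by
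\[
s\mapsto e^{2\pi\ii u-\tau v},\qquad t\mapsto e^{-v}.
\]
This map is injective, because $ds/s$ and $dt/t$ span the first de Rham cohomology of the torus. Each finite-dimensional subspace of $\ft$ thus embeds in some $L/L_{\ge n}$, and so $U(\ft)$ embeds in $\hD/\hbar$. Hence $U/\hbar U=U(\ft)$ and $\Phi_0$ is injective. Since $\hD$ has no torsion by Theorem~\ref{thm:PBW}, $\Phi$ is injective.

Let $\ft^1$ be the kernel of the evaluation $\ft\to\g$ at $s=t=1$, and put $\ft^{n+1}=[\ft^1,\ft^n]$. Then $\gr\ft$ is a central extension of $\g[s-1,t-1]$. It is perfect, since it is generated in degrees $0$ and $1$ and $\ft/\ft^2$ is perfect. The map $\gr\ft\to L$ covers an invertible linear change of variables, so it is an isomorphism by the universality of $L$. The associated graded algebra of $U(\ft)$ for the powers of $\mathcal J$ is a quotient of $U(\gr\ft)$. Therefore $\Phi_0$ induces isomorphisms
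\begin{equation}\label{eq:modh}
U/(\mathcal J^n+\hbar U)\cong D/(D_{\ge n}+\hbar D).
\end{equation}

Clearly $\Phi$ induces a map $U/U_{\ge n}\to D/D_{\ge n}$. It is surjective by \eqref{eq:modh}, as $\hbar$ is nilpotent in the target. Suppose that $\Phi(y)$ has degree at least $n$. By \eqref{eq:modh} we can write $y=y'+\hbar y''$ with $y'\in\mathcal J^n$. By Theorem~\ref{thm:PBW}, $\Phi(y'')$ has degree at least $n-2$. Induction on $n$ gives $y''\in U_{\ge n-2}$, so $y\in U_{\ge n}$. \qed

\subsection{Numerical parameter}

\begin{cor}\label{cor:numerical}
Let $V$ be a finite-dimensional $D$-module on which $Z$ is a scalar, $\hbar$ is a scalar not in $\mathbb Q$, and $Q(\h)$ acts nilpotently. Then \eqref{eq:Phi} defines an action of the quantum toroidal algebra with $q=e^{\pi\ii\hbar}$ on $\Sol(V)$, and $b_{i,k}=e^{\pi\ii\zeta}T_{i,k}$.
\end{cor}

\begin{proof}
Multiply the action in degree $n$ by $\lambda^n$. The connection is then polynomial in $\lambda$. The eigenvalues of $\ad r$ are rational multiples of $\lambda^2\hbar$. So the normalized wall solution on a transversal line is meromorphic in $\lambda$, with poles only where $\lambda^2\hbar\in\mathbb Q\setminus\{0\}$. The same is true of $E^\pm$ by the formulas in Section~\ref{ss:ev}. The relations and the formula for $b_{i,k}$ hold for the Taylor series at $\lambda=0$ by Theorem~\ref{thm:main}. Hence they hold at $\lambda=1$.
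\end{proof}

\appendix
\section{Rank one}\label{app}

We prove Proposition~\ref{prop:rankone}. Write $h=[e,f]$ and $A=A(h)/2$. In the coordinate $y=2\pi\ii\alpha$, the equation is
\[
\Psi'=\big(A+\tfrac\hbar2p\,\kappa\big)\Psi,\qquad p=\frac{e^y}{e^y-1}.
\]
Our solutions are $\Psi=\Theta(e^y)e^{Ay}$ and $\Psi_0=\Theta_0(y)(-y)^{\hbar\kappa/2}$, with $\Theta(0)=\Theta_0(0)=1$. We continue all solutions from $\Re y<0$ to $\Re y>0$ through the interval $(0,2\pi\ii)$.

\subsection{Evaluation modules}\label{ss:ev}

We have $\ev(A)=-\hbar\kappa/4$. Thus $\ev$ sends both solutions to $(e^{-y/2}-e^{y/2})^{\hbar\kappa/2}$, and $\ev(C)=1$.

Let $v_j=f^jv_0/j!$ be the standard basis of the simple module of highest weight $m$, and put $n=m-2j$. From \eqref{eq:shift} and $\xi(u)=1+[x^+(u),f]$ we get
\[
x^+(u)v_j=\frac{\hbar(m-j+1)}{u-\frac\hbar2(n+1)}v_{j-1},\qquad
\xi(u)v_j=\frac{u^2-\frac{\hbar^2}4(m+1)^2}{\big(u-\frac\hbar2(n-1)\big)\big(u-\frac\hbar2(n+1)\big)}v_j .
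\]
A factor $u-a$ of $\xi(u)$ contributes $\Gamma(1+a-u)^{-1}$ to $g^-(u)$. Therefore
\begin{align*}
E^+v_j&=\frac{q^{1/2}(m-j+1)\Gamma(1+\hbar)\Gamma(1-\hbar)}{\Gamma(1+j\hbar)\Gamma(1-(m-j+1)\hbar)}v_{j-1}\\
&=q^{1/2}[m-j+1]_q\frac{\Gamma(1+(m-j+1)\hbar)}{\Gamma(1+j\hbar)}v_{j-1}.
\end{align*}
Put $w_j=q^{-j/2}\prod_{a=1}^j\Gamma(1+a\hbar)\prod_{a=1}^{m-j}\Gamma(1+a\hbar)\,v_j$. Then $E^+w_j=[m-j+1]_qw_{j-1}$, and the commutation relation forces $E^-w_j=[j+1]_qw_{j+1}$. We have $\tilde sv_j=(-1)^{m-j}v_{m-j}$ and $\kappa v_j=(2j(m-j)+m)v_j$. Hence $\tilde sq^{\kappa/2}w_j$ is given by \eqref{eq:Lusztig}. This proves Proposition~\ref{prop:rankone}(i).

\subsection{An auxiliary equation}

By (Y1), it suffices to prove (ii) on the modules $V_\lambda$ of Section~\ref{ss:trig}. Both sides are holomorphic at $\lambda=0$. So we may assume that $\hbar=\lambda$ is nonzero, purely imaginary and as small as we wish. Then $y^{\hbar\kappa}$ and $y^{\hbar h}$ are bounded as long as $\arg y$ is bounded.

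Let $\sigma$ be the shift $x^\pm_r\mapsto x^\pm_{r+1}$. The defining relations give
\begin{gather*}
\Ad(\xi(u))^{\pm1}x^\pm_r=\frac{u-\sigma+\hbar}{u-\sigma-\hbar}\,x^\pm_r,\qquad [A,x^\pm(u)]=\pm(ux^\pm(u)-\hbar x_0^\pm),\\
[e,x^+(u)]=-x^+(u)^2,\qquad[e,x^-(u)]=\xi(u)-1 .
\end{gather*}
Let $k(u)=1-\hbar h/2u+\cdots$ be the formal series with $k(u)k(u-\hbar)\xi(u)=1$. Taking logarithms, we see that $\Ad(k(u))^{\mp1}$ acts on $x^\pm_r$ by $1+\hbar/(u-\sigma)$. Thus
\begin{equation}\label{eq:k}
[e,k(u)]=k(u)x^+(u),\qquad[k(u),f]=x^-(u)k(u).
\end{equation}
On $V$ these are linear equations over $\C(u)$ for an element of the commutative algebra generated by the $h_r$. So they have a rational solution whose expansion has the same first two terms. From now on $k$ is such a solution, and we use $k(u/\lambda)$ on $V_\lambda$. All poles of $k^{\pm1}$, $\xi^{\pm1}$ and $x^\pm$ are then close to $0$.

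Define block matrices acting on $\C^2\otimes V_\lambda$ by
\begin{gather*}
S_+=\begin{pmatrix}1&0\\x^+(u)&1\end{pmatrix},\qquad S_-=\begin{pmatrix}1&x^-(u)\\0&1\end{pmatrix},\qquad\Omega=\begin{pmatrix}\kappa/2&f\\e&\kappa/2\end{pmatrix},\\
\Lambda=\diag(A+u,A),\qquad N=\diag(\xi k,k),\qquad\sR=S_-NS_+ .
\end{gather*}
Consider the equation
\begin{equation}\label{eq:aux}
\psi'=\sL(u)\psi,\qquad\sL(u)=\sL_0(u)+\hbar p\,\Omega,\qquad\sL_0(u)=\begin{pmatrix}A+u&0\\-\hbar e&A\end{pmatrix}=S_+^{-1}\Lambda S_+ .
\end{equation}
The next lemma is a case of the compatibility of the Casimir and qKZ equations~\cite{TV,TL11}.

\begin{lem}\label{lem:gauge}
The matrix $\diag(e^y,1)\,\sR(u)$ maps solutions of \eqref{eq:aux} for $u$ to solutions for $u+1$.
\end{lem}

\begin{proof}
The entries of $\sR$ are $\sR_{11}=\xi k+x^-kx^+$, $\sR_{12}=x^-k$, $\sR_{21}=kx^+$ and $\sR_{22}=k$. The relations above give
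\[
[e,\sR_{22}]=\sR_{21},\quad[e,\sR_{21}]=0,\quad[e,\sR_{12}]=\sR_{11}-\sR_{22},\quad[f,\sR_{22}]=-\sR_{12}.
\]
Hence $\sR_{11}=\sR_{22}-[f,\sR_{21}]$ and $[e,\sR_{11}]=-\sR_{21}$. So $\sR$ commutes with the diagonal action of $e$ on $\C^2\otimes V_\lambda$. It has weight zero, so it commutes with the diagonal $\fsl_2$. The diagonal action of $\kappa$ is $2\Omega+1$. Therefore
\[
\sR\sL\sR^{-1}=S_-\Lambda S_-^{-1}+\hbar p\,\Omega=\begin{pmatrix}A+u&-\hbar f\\0&A\end{pmatrix}+\hbar p\,\Omega .
\]
Since $p-1=e^{-y}p$, the gauge transformation $\diag(e^y,1)$ turns this into $\sL(u+1)$.
\end{proof}

Let $|\Re u|<3/4$, and put $A_+=A+\hbar\kappa/2$. The Frobenius method at $e^y=0$ and at $e^y=\infty$ gives unique solutions of \eqref{eq:aux} of the form
\[
\Xi(u)=\Theta_-(e^y)\,e^{\sL_0y}S_+^{-1}=\Theta_-(e^y)\,S_+^{-1}e^{\Lambda y},\qquad
\psi(u)=\Theta_+(e^{-y})\,e^{(A_++u)y}C_+ .
\]
Here $\Theta_-(0)=1$, and $\Theta_+$ is a block column with $\Theta_+(0)=\binom10$. The constant $C_+$ is defined by $\Psi=(1+O(e^{-y}))e^{A_+y}C_+$ as $\Re y\to+\infty$. The recursions divide only by operators with eigenvalues close to $n$ or $n\pm u$ $(n\ge1)$. Hence $\Theta_\pm$ are holomorphic in $(u,\lambda)$. Put
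\[
M(u)=\binom{M_1}{M_2}=\Xi(u)^{-1}\psi(u).
\]
Then $S_+^{-1}M$ is holomorphic. That is, $M_1$ and $M_2-x^+M_1$ are holomorphic in the strip.

\begin{lem}\label{lem:difference}
For $\Re u=-1/2$ there is an operator $X(u)$ with $N(u)M(u)=M(u+1)X(u)$.
\end{lem}

\begin{proof}
Apply the matrix of Lemma~\ref{lem:gauge} to $\Xi(u)$. The result is
\[
\diag(e^y,1)\big(S_-(u)+O(e^y)\big)\diag(e^{-y},1)\cdot e^{\Lambda(u+1)y}N(u).
\]
The first factor is holomorphic at $e^y=0$, and its value there is lower unitriangular. This value intertwines $\Lambda(u+1)$ with $\sL_0(u+1)$, so it equals $S_+(u+1)^{-1}$. By uniqueness the result is $\Xi(u+1)N(u)$.

Applied to $\psi(u)$, the same matrix gives a column holomorphic at $e^{-y}=0$, multiplied by $e^{(A_++u+1)y}C_+$. The value of this column is $\binom{\sR_{11}}0$. The equation forces $[\sR_{11},A_+]=0$. So the result is $\psi(u+1)X(u)$ with $X=C_+^{-1}\sR_{11}C_+$.
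\end{proof}

\subsection{Asymptotics}

\begin{lem}\label{lem:asymptotics}
Let $|\Re u|\le1/2$ and $|\Im u|\to\infty$.
\begin{enumerate}
\item[(i)] We have $M_1=1+O(1/u)$, uniformly in small $\lambda$.
\item[(ii)] $M_2$ is bounded. If two modules have the same restriction to $\fsl_2$, then the difference of their functions $CM_2C^{-1}$ tends to zero.
\end{enumerate}
\end{lem}

\begin{proof}
Put $v=u-1/2$ and $\chi=\diag(e^{-uy},1)\Psi^{-1}\psi(u)$. Then $\chi'=(a_+e^{vy}+a_-e^{-vy})\chi$, where
\[
a_+=\frac\hbar{2\sinh(y/2)}\begin{pmatrix}0&0\\\Psi^{-1}e\Psi&0\end{pmatrix},\qquad
a_-=\frac\hbar{2\sinh(y/2)}\begin{pmatrix}0&\Psi^{-1}f\Psi\\0&0\end{pmatrix}.
\]
The line $\mathcal L=\{\Re(vy)=0\}$ is almost horizontal. Along it and its parallels, $|e^{uy}|$ is a constant multiple of $e^{\Re y/2}$. On the other hand $\Psi^{\pm1}$, $e^{\pm Ay}$ and $e^{\pm A_+y}$ are $O(e^{|y|/20})$. Hence $\chi$ tends to $\binom10$ at the right end and to $M(u)$ at the left end.

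We use the following estimate on a ray or line where $|e^{vy}|=1$. Put
\[
\delta=|v|^{-1}\sum_\pm\Big(\sup|a_\pm|+\int\big(|a_\pm|^2+|a_\pm'|\big)|dy|\Big).
\]
If $\delta$ is small, the transport matrix is $1+O(\delta)$. Indeed, the substitution $\chi=\big(1+v^{-1}(a_+e^{vy}-a_-e^{-vy})\big)\tilde\chi$ gives an equation whose coefficient has $L^1$-norm $O(\delta)$.

For (i) use the line $\pi\ii+\mathcal L$. The constants $e^{\pm\pi\ii v}$ are removed by a diagonal conjugation, which does not change the diagonal blocks. Then $\delta=O(1/v)$.

For (ii) use the two rays $|vy|\ge\varrho$ of $\mathcal L$, joined by a semicircle above $0$. On the rays we have $a_\pm=O(e^{-|y|/4}|y|^{-1})$ and $a_\pm'=O(e^{-|y|/4}|y|^{-2})$. So their transport matrices are $1+O(1/\varrho)$, uniformly in $u$.

On the semicircle put $y=\eta/\nu$, where $\nu=\mp\ii v$ for $\pm\Im u>0$. Then $\Psi=\Theta_0(y)(-\eta)^{\hbar\kappa/2}G$, where $G=\nu^{-\hbar\kappa/2}C$ and its inverse are bounded. For fixed $\varrho$, the coefficient of the equation for $G\chi$ in the variable $\eta$ converges uniformly on $|\eta|=\varrho$ to
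\[
\frac\hbar\eta\,(-\eta)^{-\hbar\kappa/2}\begin{pmatrix}0&e^{\mp\ii\eta}f\\e^{\pm\ii\eta}e&0\end{pmatrix}(-\eta)^{\hbar\kappa/2}.
\]
The transport matrix $\Sigma_\varrho^\pm$ of this limit depends only on the $\fsl_2$-module. The total transport matrix is
\[
\Sigma(u)=\big(1+O(1/\varrho)\big)\,G^{-1}\big(\Sigma^\pm_\varrho+o(1)\big)G\,\big(1+O(1/\varrho)\big).
\]
Fixing one large $\varrho$, we see that $\Sigma(u)$ is bounded. Moving the outer factors to the left-hand side, we then get
\[
\limsup_{\pm\Im u\to\infty}\big|C\Sigma(u)C^{-1}-\nu^{\hbar\kappa/2}\Sigma_\varrho^\pm\nu^{-\hbar\kappa/2}\big|=O(1/\varrho).
\]
Since $\varrho$ is arbitrary and $M=\Sigma\binom10$, this proves (ii).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:rankone}(ii)}

We have $M_1=1$ at $\lambda=0$. Together with Lemma~\ref{lem:asymptotics}(i), this shows that $M_1$ is invertible on $|\Re u|\le1/2$ for small $\lambda$. Put $\rho=M_2M_1^{-1}$. Then $\rho-x^+$ is holomorphic on this strip. By Lemma~\ref{lem:difference}, for $\Re u=-1/2$,
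\[
\rho(u+1)=k(u)\rho(u)k(u)^{-1}\xi(u)^{-1}.
\]

Put $\gamma(u)=\lim_{n\to\infty}n^{-\hbar h/2}k(u-1)\cdots k(u-n)$. The functions $\gamma$ and $g^-$ are holomorphic and invertible on the strip. They satisfy $\gamma(u+1)=k(u)\gamma(u)$ and $g^-(u+1)=\xi(u)g^-(u)$. Taking logarithms, we find
\[
\gamma(u)=(1+o(1))(-u)^{-\hbar h/2},\qquad g^-(u)=(1+o(1))(-u)^{\hbar h}\qquad(|\Im u|\to\infty).
\]
The function $\tilde\rho=\gamma^{-1}\rho\,\gamma g^-$ therefore takes equal values on the two sides of the strip. By Lemma~\ref{lem:asymptotics},
\begin{equation}\label{eq:ends}
\tilde\rho(u)=(-u)^{\hbar h/2}M_2(u)(-u)^{\hbar h/2}+o(1).
\end{equation}

We have $x^+(u)=\hbar(u-\sigma)^{-1}e$ with $\sigma=\ad A$. So \eqref{eq:k} gives
\[
\gamma(u)^{-1}x^+(u)\gamma(u)=\frac{\Gamma(1-u+\sigma)}{\Gamma(1-u+\sigma-\hbar)}\,\frac\hbar{u-\sigma}\,e .
\]
This differs from $x^+(u)/\Gamma(1-\hbar)$ by a holomorphic function. Integrate $\tilde\rho$ around the rectangle with vertices $\pm\frac12\pm\ii n$, and use $\Gamma(\hbar)\Gamma(1-\hbar)=2\pi\ii/(q-q^{-1})$. The vertical sides cancel, and we obtain
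\[
q^{-1/2}(q-q^{-1})\,\cE^+_0=\int_{-1/2}^{1/2}\big(\tilde\rho(a-\ii n)-\tilde\rho(a+\ii n)\big)\,da .
\]

Conjugate by $C$, which commutes with $h$, and let $n\to\infty$. By \eqref{eq:ends} and Lemma~\ref{lem:asymptotics}(ii), the operator $C\cE_0^+C^{-1}$ is the same on any two modules with the same restriction to $\fsl_2$. Compare $V_\lambda$ with the pull-back of its restriction by $\ev$. Since $\ev(C)=1$, we get $C\cE_0^+C^{-1}=E^+$.

Finally, $C\cE_0^-C^{-1}-E^-$ has weight $-2$, and it commutes with $E^+$ by Proposition~\ref{prop:GTL}. By Section~\ref{ss:ev}, $E^+$ is conjugate to $e$ by an operator of weight zero. A finite-dimensional $\fsl_2$-module has no highest weight vector of negative weight. Hence $C\cE_0^-C^{-1}=E^-$. \qed

\end{document}
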